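# The cone theorem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cone theorem for log canonical pairs of any dimension over an algebraically closed field of any characteristic $p>0$. Every negative extremal ray is spanned by a rational curve of length at most $\dim X+1$. The proof assumes neither resolution of singularities nor $F$-purity. We also prove a numerical canonical bundle formula in any relative dimension.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A *pair* $(X,\Delta)$ consists of a normal quasi-projective variety and an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. It is *log canonical* (lc) at a scheme point $\xi$ if every divisor over $X$ whose centre contains $\xi$ has nonnegative log discrepancy.

Tanaka [T2] showed that in characteristic $p$ the base of a klt Mori fibre space need not be klt. He also showed that a relatively numerically trivial line bundle on it need not be relatively trivial. This raises the question of which foundations of Mori theory survive without vanishing theorems. We prove that the cone theorem does.

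**Theorem A.** *Let $(X,\Delta)$ be a pair of dimension $n$, and let $\pi:X\to S$ be a projective morphism to a quasi-projective variety. Suppose $(X,\Delta)$ is lc outside a closed subset $Z$. Let $\mathcal C_Z\subset\overline{NE}(X/S)$ be the closed cone generated by the contracted curves in $Z$. Then there are countably many rational curves $\Gamma_i$, contracted by $\pi$, such that*
$$0<-(K_X+\Delta)\cdot\Gamma_i\le n+1$$
*and*
$$\overline{NE}(X/S)=\overline{NE}(X/S)_{K_X+\Delta\ge0}+\mathcal C_Z+\sum_i\mathbb R_{\ge0}[\Gamma_i].$$
*For each $\pi$-ample $\mathbb R$-divisor $B$, only finitely many $\Gamma_i$ satisfy $(K_X+\Delta+B)\cdot\Gamma_i<0$.*

For an lc pair one takes $Z=\emptyset$. Projective space shows that $n+1$ is optimal.

**Corollary B.** *Let $(X,\Delta)$ be a projective lc pair of dimension $n$, and let $H$ be an ample Cartier divisor.*

1. *$K_X+\Delta+(n+1)H$ is nef. If $X$ contains no rational curve, then $K_X+\Delta$ is nef.*
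2. *If $m(K_X+\Delta)$ is Cartier and not nef for a positive integer $m$, then $\sup\{t: H+t(K_X+\Delta)\text{ is nef}\}$ is rational, with denominator at most $m(n+1)$.*
3. *If $-(K_X+\Delta)$ is ample, then $\overline{NE}(X)$ is spanned by finitely many rational curves, and every numerically trivial line bundle on $X$ is torsion.*

Tanaka's basic example is a log del Pezzo surface dominating a curve with trivial canonical class. That curve has a purely inseparable cover by a projective line. Our second theorem says that, numerically, inseparable covers account for every such loss of positivity. For a normal projective variety $V$ of dimension $d\ge1$ and an ample Cartier divisor $H$, put
$$\delta_H(V)=\inf_{g:V'\to V}\frac{K_{V'}\cdot(g^*H)^{d-1}}{\deg g}.$$
Here $g$ runs over the finite purely inseparable surjections from normal varieties.

**Theorem C.** *Let $(X,\Delta)$ be a projective pair and $f:X\to V$ a morphism with $f_*\mathcal O_X=\mathcal O_V$. Assume $(X,\Delta)$ is lc along the generic fibre. Suppose $K_X+\Delta+aL\sim_{\mathbb R}f^*N$, where $a\ge0$, $L$ is ample Cartier and $N$ is $\mathbb R$-Cartier. Then $N\cdot H^{d-1}\ge\delta_H(V)$. In particular, $N\cdot H^{d-1}\ge0$ if $V$ is not uniruled.*

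### Previous results

In characteristic zero the cone theorem is classical; see [KM]. In characteristic $p$ it was proved in the following cases.

- Mori [Mor] proved it for smooth varieties with $\Delta=0$.
- For log surfaces, see [T1]. For threefolds it is due, in increasing generality, to Keel [Kee], Cascini–Tanaka–Xu [CTX], Birkar–Waldron [BW] and others, including [HNT, DW].
- In dimension four, the best result I know is Waldron's [Wal], from August 2026. It treats $\mathbb Q$-factorial lc pairs with $p>5$ and $K_X+\Delta$ numerically equivalent to an effective divisor, and it assumes log resolutions. It also allows imperfect and mixed characteristic bases, which are not treated here.

In arbitrary dimension, [CTX] proved a rationality theorem and the ampleness of strictly nef adjoint divisors for strongly $F$-regular pairs.

The usual canonical bundle formula fails in characteristic $p$. Witaszek [Wit] proposed repairing it with inseparable covers of the base, and did so in relative dimension one. Benozzo [Ben] treats fibrations over curves with lc general fibres, assuming the minimal model program.

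Theorems A and C are unconditional in all dimensions and all positive characteristics. We do not prove that the extremal rays can be contracted.

### Method

The main step is Theorem 5.1. It bounds the degree of $K_X+\Delta$ on a subvariety with nonnegative conormal directions from below by $\delta_H$. We filter the local ring of the subvariety by the slopes of ideal sheaves. By Section 4, the Cartier operator is bounded for this filtration. By Section 3, it is then bounded for a single valuation. By Section 2, this bounds the log discrepancy of a divisor. The Cartier operator is never required to be surjective at singular points, which is why log canonicity suffices.

We write $q=p^e$ with $e\ge1$, and $F$ for the absolute Frobenius.

## 2. Log discrepancies of arbitrary valuations

Fix $q$. Let $K/k$ be finitely generated of transcendence degree $n$, and let $0\ne\omega\in\Omega^n_{K/k}$. With $\mathsf C$ the Cartier operator on top forms, put $\Phi_\omega(f)=\mathsf C^e(f\omega)/\omega$. This map is additive and satisfies
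$$\Phi_\omega(g^qf)=g\Phi_\omega(f),\qquad \Phi_{g\omega}(f)=\Phi_\omega(gf)/g.$$
If $x_1,\dots,x_n$ is a separating transcendence basis and $\omega=\bigwedge d\log x_j$, then
$$\Phi_\omega\Big(\sum_{0\le i_1,\dots,i_n<q}a_I^qx^I\Big)=a_0.$$
Hence on a finite separable extension of $K$, the map $\Phi_\omega$ extends the one on $K$ and commutes with the trace. On $K(y)$ we have
$$\Phi_{\omega\wedge d\log y}\Big(\sum a_iy^i\Big)=\sum\Phi_\omega(a_{qi})y^i.\tag{2.1}$$

Valuations are real valued and trivial on $k$. They carry the topology of pointwise convergence. We call $t\cdot\operatorname{ord}_E$ *divisorial* for every $t\ge0$, so the trivial valuation is included. By Zariski's theorem, a nontrivial valuation is divisorial exactly when its residue field has transcendence degree $n-1$. The *Gauss extension* of $v$ to $K(y)$ with parameter $\gamma\in\mathbb R$ is $\sum a_iy^i\mapsto\min_i(v(a_i)+i\gamma)$.

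Following the idea of Canton [Can], define
$$A(v,\omega)=\sup_{\Phi_\omega(f)\ne0}\frac{v(f)-q\,v(\Phi_\omega f)}{q-1}\in\mathbb R\cup\{\infty\}.$$
It has three elementary properties.

- **(V1)** $A(v,g\omega)=A(v,\omega)+v(g)$.
- **(V2)** $A(t\operatorname{ord}_E,\omega)=t(1+\operatorname{ord}_E\omega)$.
- **(V3)** If $u$ extends $v$ to $K(y)$, then $A(u,\omega\wedge d\log y)\ge A(v,\omega)$. Equality holds for Gauss extensions.

Property (V1) is immediate. For (V2), let $x_1$ be a uniformizer and let $x_2,\dots,x_n$ lift a separating transcendence basis of $k(E)$. Then $\operatorname{ord}_E(\sum a_I^qx^I)=\min_I(q\operatorname{ord}_Ea_I+i_1)$. So both sides of (V2) vanish for $\bigwedge d\log x_j$, and (V1) gives the general case. Property (V3) follows from (2.1), since every rational function is a polynomial divided by a $q$-th power.

Let $K'/K$ be finite separable, and let $\widehat K$ be the completion of $K$ at $v$. Then $\operatorname{Tr}_{K'/K}=\sum_uT_u$, where $u$ runs over the extensions of $v$ and $T_u:K'\to\widehat K$ is the local trace. Put
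$$\tau(u)=\inf_{f\ne0}\big(v(T_uf)-u(f)\big)\in[0,\infty).$$
By weak approximation, choose $h\in K'$ with $u(h-1)>0$ and with $u'(h)>0$ for all other extensions $u'$. Then
$$T_uf=\lim_{j\to\infty}\operatorname{Tr}(h^{q^j}f).\tag{2.2}$$

The next formula parallels one for Temkin's Kähler seminorms [Tem].

**Lemma 2.1.** *If $A(v,\omega)<\infty$, then $A(u,\omega)=A(v,\omega)+\tau(u)$.*

*Proof.* The map $\Phi=\Phi_\omega$ extends continuously to $\widehat K$, without changing the supremum that defines $A(v,\omega)$. By (2.2), $T_u\Phi=\Phi T_u$. We compute $s=\sup_{f\neq 0}\big(u(f)-q\,v(T_u\Phi f)\big)$ in two ways.

First write the expression as
$$[u(f)-q\,u(\Phi f)]-q\,[v(T_u\Phi f)-u(\Phi f)].$$
Replacing $f$ by $g^qf$ fixes the first bracket and makes $\Phi f$ an arbitrary element of $K'^*$. So $s=(q-1)A(u,\omega)-q\tau(u)$.

Next write it as
$$[v(T_uf)-q\,v(\Phi T_uf)]-[v(T_uf)-u(f)].$$
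Multiplying $f$ by elements of $K^*$ fixes the second bracket and moves $T_uf$ through a dense subset of $\widehat K$. So $s=(q-1)A(v,\omega)-\tau(u)$. Comparing the two values proves the lemma. ∎

The following proposition replaces resolution of singularities.

**Proposition 2.2.** *Let $x_1,\dots,x_n$ be a separating transcendence basis of $K$, and let $K_0=k(x_1,\dots,x_d)$. Let $v$ be trivial on $K_0$, with $A(v,\omega)<\infty$. Then for every $\theta>0$, every neighbourhood of $v$ contains a divisorial valuation $w$, trivial on $K_0$, with $A(w,\omega)<A(v,\omega)+\theta$.*

*Proof.* Call a valuation of a finitely generated extension of $K_0$ *approximable* if it has finite $A$ and satisfies the conclusion. By (V1) this does not depend on $\omega$. The trivial valuation of $K_0$ is approximable. The restrictions of $v$ to the fields $k(x_1,\dots,x_j)$ have finite $A$, by (V3) and the compatibility of $\Phi$ with finite separable extensions.

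It therefore suffices to let $v$ be an approximable valuation of some field $K$ and to prove the following three statements.

*Step 1. Every extension $u$ of $v$ to a finite separable extension $K'$ is approximable.*

Fix $\theta>0$ and choose $f$ with $v(T_uf)-u(f)<\tau(u)+\theta$. Replace $f$ by $h^{q^j}f$ with $j\gg0$. By (2.2) we then have
$$v(\operatorname{Tr}f)-u(f)<\tau(u)+\theta,\qquad u'(f)>v(\operatorname{Tr}f)\ \text{ for all extensions }u'\ne u.$$

Take a net of divisorial valuations $w_i\to v$, trivial on $K_0$, with $\limsup A(w_i,\omega)\le A(v,\omega)$. The trace is the sum of the local traces, so each $w_i$ has an extension $u_i$ with
$$u_i(f)+\tau(u_i)\le w_i(\operatorname{Tr}f).$$
The $u_i$ are divisorial. For each $g\in K'^*$, the minimal polynomials of $g$ and $1/g$ show that $u_i(g)$ is eventually bounded. After passing to a subnet, the $u_i$ therefore converge to an extension $u'$ of $v$.

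Since $\tau(u_i)\ge0$, we have $u'(f)\le v(\operatorname{Tr}f)$. This forces $u'=u$. It follows that $\limsup\tau(u_i)<\tau(u)+\theta$. Lemma 2.1 now gives $\limsup A(u_i,\omega)<A(u,\omega)+\theta$.

*Step 2. Every Gauss extension of $v$ is approximable.*

The Gauss extension depends continuously on the valuation and the parameter. For divisorial $w$, it is divisorial for a dense set of parameters: all parameters if $w$ is trivial, and those in $\mathbb Q\cdot w(K^*)$ otherwise. Apply (V3).

*Step 3. Every extension $u$ of $v$ to $K(x)$ with finite $A$ is approximable.*

If $v$ is trivial, then $u$ is divisorial. Otherwise extend $u$ to $\overline K(x)$, and recall that $K^{\rm sep}$ is dense in $\overline K$. For $a\in K^{\rm sep}$, let $u_a$ be the Gauss extension of $u|_{\overline K}$ in the variable $x-a$, with parameter $\gamma_a=u(x-a)$. Then
$$u_a(x-b)=\min\{\gamma_a,u(x-b)\}\qquad(b\in\overline K).\tag{2.3}$$
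It suffices to prove three facts about the restrictions of the $u_a$ to $K(x)$.

(i) *$u$ lies in their closure.* Given $b_1,\dots,b_s\in\overline K$, suppose that $u(x-b_1)$ is the largest of the $u(x-b_j)$. Choose $a\in K^{\rm sep}$ with $u(a-b_1)>u(x-b_1)$. By (2.3), $u_a$ and $u$ agree on every $x-b_j$. Factoring rational functions proves (i).

(ii) *$A(u_a,\omega\wedge dx)\le A(u,\omega\wedge dx)$.* Let $\tilde u$ be the Gauss extension of $u$ in a new variable $t$, with parameter $\gamma_a$. By (2.3), the isomorphism $K(x)\cong K(x+t)$ carries $u_a$ to the restriction of $\tilde u$. Moreover $d(x+t)\wedge d\log t=dx\wedge d\log t$. Apply (V3) to $K(x,t)$ over $K(x+t)$ and over $K(x)$:
$$A(u_a,\omega\wedge dx)\le A(\tilde u,\omega\wedge dx\wedge d\log t)=A(u,\omega\wedge dx).$$

(iii) *$u_a$ is approximable.* Let $y\in K[x]$ be the minimal polynomial of $a$. Its expansion in powers of $x-a$ has no constant term. Hence $u_a(y-b)=\min\{u_a(y),u(b)\}$ for all $b\in\overline K$, so $u_a|_{K(y)}$ is a Gauss extension of $v$. The extension $K(x)/K(y)$ is finite separable, so Steps 2 and 1 apply. ∎

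**Corollary 2.3.** *Let $(X,\Delta)$ be a pair, with $K_X=\operatorname{div}\omega$. Let $v$ be a valuation centred at a point $\xi$ where the pair is lc. Then $A(v,\omega)\ge v(K_X+\Delta)$.*

*Proof.* For divisorial $v$ this is the definition of lc, by (V2). In general we may assume that $v$ is nontrivial and $A(v,\omega)<\infty$.

Let $W$ be the closure of $\xi$ in a projective closure of $X$, and let $d=\dim W$. For general linear forms $\ell_0,\dots,\ell_n$, the functions $x_i=\ell_i/\ell_0$ form a separating transcendence basis. Also $(\ell_0:\dots:\ell_d)$ is defined along $W$ and maps it finitely onto $\mathbb P^d$. Thus a valuation $w$ has centre $\xi$ exactly when it is trivial on $k(x_1,\dots,x_d)$ and $w(\mathcal I_W)>0$.

The last condition is open. So the valuations $w$ of Proposition 2.2 can be taken with centre $\xi$. Then $w(K_X+\Delta)$ is computed from fixed local equations, and tends to $v(K_X+\Delta)$. The divisorial case gives the result. ∎

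## 3. From seminorms to valuations

The next lemma is a normed version of two familiar facts about $p^{-e}$-linear maps: they extend to the normalization, and minimal primes of stable radical ideals are stable.

**Lemma 3.1.** *Let $R$ be a domain containing $k$. Let $|\cdot|:R\to[0,1]$ be a submultiplicative ultrametric seminorm with $|1|=1$, and put $\rho(f)=\lim_m|f^m|^{1/m}$. Let $\Psi:R\to R$ be additive, and suppose that for some $C>0$*
$$\Psi(g^qf)=g\Psi(f),\qquad|\Psi f|\le C|f|^{1/q}.$$
*Let $c\in R$ satisfy $\rho(c)>0$. Assume that the extension of $\Psi$ to $R[1/c]$ is surjective and maps no nonzero prime ideal into itself. Then $\operatorname{Frac}R$ has a valuation $v$, nonnegative on $R$, such that*
$$v(c)=-\log\rho(c),\qquad v(\Psi f)\ge v(f)/q-\log C\quad\text{for all }f\in\operatorname{Frac}R.$$

*Proof.* Let $M$ be the space of multiplicative seminorms $|\cdot|_s\le|\cdot|$ with $|1|_s=1$. By [Ber, Theorems 1.2.1 and 1.3.1], applied to the separated completion of $R$, the space $M$ is compact and $\rho(f)=\max_{s\in M}|f|_s$. We first prove
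$$|\Psi f|_s\le C\rho(f)^{1/q}\qquad\text{whenever }|c|_s>0.\tag{3.1}$$

For $a\in R$, let $\|a\|$ be the least constant such that $|ay|\le\|a\|\rho(y)$ for all $y\in R$, and put $\|a\|=\infty$ if there is none. Then $\rho(a)\le|a|\le\|a\|$.

By surjectivity, $c^m=\Psi(z)$ for some $m$ and some $z\in R$. Put $x=c^{2m}=\Psi(c^{mq}z)$. Then $xR\subset\Psi(xR)$, so for each $j$ we can write $x=\Psi^j(z_j)$ with $z_j\in R$. Hence
$$|xy|=|\Psi^j(z_jy^{q^j})|\le C^{1+q^{-1}+\dots+q^{1-j}}\,|y^{q^j}|^{1/q^j}.$$
Letting $j\to\infty$ shows that $\|x\|<\infty$.

If $\|a\|<\infty$, then
$$|a\Psi(f)y|=|\Psi(a^qfy^q)|\le C\big(\|a\|\,\rho(a^{q-1}fy^q)\big)^{1/q}\le C\rho(f)^{1/q}\|a\|\rho(y).$$
So $\|a\Psi(f)\|\le C\rho(f)^{1/q}\|a\|$. Iterating from $a=x$ gives
$$|x|_s\,|\Psi f|_s^j\le\big(C\rho(f)^{1/q}\big)^j\|x\|.$$
Taking $j$-th roots proves (3.1).

By compactness and Zorn's lemma, there is a minimal closed subset $\Sigma\subset M$ on which every $f\in R$ attains $\rho(f)$. Choose $s\in\Sigma$ with $|c|_s=\rho(c)$. Fix $f\in R$ and $\theta>0$. Let $U\subset\Sigma$ be the open neighbourhood of $s$ consisting of the points $t$ with
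$$|c|_t>0,\qquad|f|_t<|f|_s+\theta,\qquad|\Psi f|_t>|\Psi f|_s-\theta.$$

By minimality, some $g\in R$ with $\rho(g)>0$ does not attain $\rho(g)$ on the compact set $\Sigma\setminus U$. It attains $\rho(g)$ at some $t\in U$. For $j\gg0$ we then have $\rho(fg^{qj})\le(|f|_s+\theta)\rho(g)^{qj}$. Apply (3.1) to $fg^{qj}$ at $t$ and divide by $\rho(g)^j$:
$$|\Psi f|_s-\theta\le C(|f|_s+\theta)^{1/q}.$$

Thus $|\Psi f|_s\le C|f|_s^{1/q}$ on $R$. The kernel of $|\cdot|_s$ is therefore a $\Psi$-stable prime not containing $c$, so it is zero. Put $v=-\log|\cdot|_s$. The inequality extends to fractions, written as $f/g^q$. ∎

## 4. Slopes of Frobenius direct images

Let $V$ be normal projective of dimension $d\ge1$, and let $H$ be ample Cartier. A *cover* is a finite surjection $g:V'\to V$ with $V'$ normal. On a cover we use the normalized degree
$$\deg D=D\cdot(g^*H)^{d-1}/\deg g.$$

Sheaves and their pullbacks are taken modulo torsion when computing slopes. Let $\lambda(E)$ be the infimum of the slopes of nonzero torsion-free quotients of pullbacks of $E$ to purely inseparable covers. Let $\lambda^+(E)$ be the corresponding supremum over subsheaves. These are Langer's $L_{\min}$ and $L_{\max}$ [Lan]. They ignore closed subsets of codimension two. We put $\lambda(E)=\infty$ if $E$ is torsion.

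We use the following standard facts.

- **(S1)** For $E$ of positive rank, $\lambda(E)$ is finite and $\lambda^+(E)=-\lambda(E^\vee)$. Both are invariant under pullback to any cover. (For separable covers, use Galois descent of the Harder–Narasimhan filtration.) Globally generated sheaves have $\lambda\ge0$.
- **(S2)** A generically nonzero map $E\to G$ gives $\lambda(E)\le\lambda^+(G)$. A generically surjective one gives $\lambda(E)\le\lambda(G)$. An exact sequence $E'\to E\to E''\to0$ gives $\lambda(E)\ge\min\{\lambda(E'),\lambda(E'')\}$.
- **(S3)** $\lambda(E\otimes G)\ge\lambda(E)+\lambda(G)$.

For smooth $V$, (S3) follows from two theorems. Some Frobenius pullback of any torsion-free sheaf has strongly semistable Harder–Narasimhan factors [Lan, Theorem 2.7]. Tensor products of strongly semistable sheaves are strongly semistable ([RR], [Lan, §6]).

For normal $V$, de Jong's theorem [dJ], Stein factorization and (S1) let us assume there is a birational morphism $\sigma:\tilde V\to V$ with $\tilde V$ smooth projective. Let $\lambda_t$ be computed on $\tilde V$ with the polarization $\sigma^*H+t\tilde H$, where $\tilde H$ is ample. Then $\lambda_0(\sigma^*E)=\lambda(E)$. The function $\lambda_t$ is an infimum of continuous functions of $t$, and for a globally generated sheaf it is nondecreasing. After twisting, this shows that $\lambda_t\to\lambda_0$ as $t\downarrow0$. So (S3) follows from the smooth case.

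**Proposition 4.1.** *For every coherent sheaf $G$ of positive rank on $V$,*
$$\lambda(F^e_*G)\ge\frac{\lambda(G)-\deg K_V}{q}+\delta_H(V).$$

*Proof.* We may assume $G$ is torsion free. Put $E=F^e_*G$, and fix a small $\theta>0$.

*Step 1. On some purely inseparable cover $g:V'\to V$ there is an exact sequence $0\to E'\to g^*E\to Q\to0$, modulo torsion, with $Q\neq0$ torsion free and*
$$\lambda^+(Q)\le\lambda(E)+\theta\le\lambda(E').\tag{4.1}$$

Write $\epsilon(Q)=\deg Q-\lambda(E)\operatorname{rk}Q$. This is nonnegative on quotients of pullbacks of $E$. Let $r$ be the largest positive rank for which its infimum over such quotients is zero. Quotients of larger rank then have $\epsilon\ge\theta_0$ for some $\theta_0>0$ independent of $\theta$.

Choose $Q$ of rank $r$ with $\epsilon(Q)<\theta$. A saturated subsheaf $Q_1$ of a pullback of $Q$ has $\epsilon(Q_1)=\epsilon(Q)-\epsilon(Q/Q_1)<\theta$. A nonzero torsion-free quotient $E_1$ of a pullback of $E'$ has $\epsilon(E_1)+\epsilon(Q)\ge\theta_0$. This gives (4.1) once $\theta\le\theta_0/(1+\operatorname{rk}E)$.

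*Step 2. We choose the cover minimally.*

The quotient $Q$ defines a closed point of the Grassmannian of the generic fibre of $E$ over $k(V)$. Replace $k(V')$ by the residue field of this point. The sequence descends, and (4.1) persists by (S1). Now $V'$ embeds generically in the relative Grassmannian, whose relative cotangent bundle pulls back to $E'\otimes Q^\vee$. So, outside codimension two, there is a generically surjective map $E'\otimes Q^\vee\to\Omega_{V'/V}$. Therefore
$$\lambda(\Omega_{V'/V})\ge0.$$

For a sheaf $G'$ on $V'$, write $g^*g_*G'=p_{1*}p_2^*G'$ using $V'\times_VV'$. The ideal of the diagonal is nilpotent. Its powers give a finite filtration whose graded pieces are quotients of $\Omega_{V'/V}^{\otimes i}\otimes G'$. Hence $\lambda(g_*G')\ge\lambda(G')$.

Outside codimension two, duality gives $(g_*Q)^\vee=g_*(Q^\vee\otimes\omega_{V'}\otimes g^*\omega_V^{-1})$. Consequently
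$$\lambda^+(g_*Q)\le\lambda^+(Q)+\deg K_V-\deg K_{V'}.\tag{4.2}$$

*Step 3. We apply duality for Frobenius.*

The quotient $Q$ gives a nonzero map $F^e_*G\to g_*Q$. On the smooth locus of $V$, duality turns it into a generically nonzero map
$$G\to F^{e*}(g_*Q)\otimes\omega_V^{1-q}.$$
By (4.1) and (4.2),
$$\lambda(G)\le q\lambda^+(g_*Q)+(1-q)\deg K_V\le q\big(\lambda(E)+\theta-\deg K_{V'}\big)+\deg K_V.$$
Use $\deg K_{V'}\ge\delta_H(V)$ and let $\theta\to0$. ∎

## 5. A subadjunction inequality

**Theorem 5.1.** *Let $(X,\Delta)$ be a pair, and let $W\subset X$ be a projective subvariety of dimension $d\ge1$. Assume the pair is lc at the generic point $\eta$ of $W$. Let $\nu:V\to W\subset X$ be the normalization, and let $H$ be ample Cartier on $V$. Suppose $W$ is an irreducible component of the zero set of a coherent ideal $\mathfrak a$ with $\lambda(\nu^*\mathfrak a)\ge0$. Then*
$$\nu^*(K_X+\Delta)\cdot H^{d-1}\ge\delta_H(V).$$

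Here $\nu^*\mathfrak a$ is the pullback of $\mathfrak a$ as a module.

*Proof.* If $W=X$, this follows from $\Delta\ge0$. So assume that $W\ne X$ and that $\delta=\delta_H(V)>-\infty$. For sheaves and $\mathbb R$-Cartier divisors on $X$, write $\lambda(\mathcal G)=\lambda(\nu^*\mathcal G)$ and $\deg D=\deg\nu^*D$. Since $\nu^*$ is right exact, (S2) and (S3) still apply.

Let $I$ be the ideal of $W$. For $r\gg0$, adding $I^r$ to $\mathfrak a$ does not change it at $\eta$, so does not decrease $\lambda(\mathfrak a)$. Thus we may assume $I^r\subset\mathfrak a\subset I$.

*Step 1. There is a constant $c_0$ such that, for all $e$ and all coherent sheaves $\mathcal G$ on $X$,*
$$\lambda(F^e_*\mathcal G)\ge\frac{\lambda(\mathcal G)-c_0}{q}+\delta.\tag{5.1}$$

First let $\mathcal G$ be an $\mathcal O_W$-module, and let $\mathfrak c\subset\mathcal O_V$ be the conductor. The map $\nu_*(\mathfrak c\otimes\nu^*\mathcal G)=\nu_*\mathfrak c\otimes\mathcal G\to\mathcal G$ is a generic isomorphism. For any sheaf $G'$ on $V$, the map $\nu^*\nu_*G'\to G'$ is an isomorphism modulo torsion. So Proposition 4.1 gives
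$$\lambda(F^e_*\mathcal G)\ge\lambda\big(F^e_*(\mathfrak c\otimes\nu^*\mathcal G)\big)\ge\frac{\lambda(\mathcal G)+\deg\mathfrak c-\deg K_V}{q}+\delta.$$

In general, $\nu^*F^e_*\mathcal G=\nu^*F^e_*(\mathcal G/I^{[q]}\mathcal G)$. Filter $\mathcal G/I^{[q]}\mathcal G$ by the images of
$$\mathfrak a^i(I^j+\mathfrak a)\mathcal G,\qquad i\ge0,\quad0\le j<r,$$
in lexicographic order. This filtration is finite. Its graded pieces are $\mathcal O_W$-modules, and they are quotients of $\mathfrak a^{\otimes i}\otimes I^{\otimes j}\otimes\mathcal G$. As $\lambda(\mathfrak a)\ge0$, each has $\lambda\ge\lambda(\mathcal G)-r|\lambda(I)|$. The first case, the exactness of $F^e_*$ and (S2) now give (5.1).

*Step 2. We define a seminorm on $R=\mathcal O_{X,\eta}$.*

For $f\in R$ put
$$\varphi(f)=\sup\{\lambda(J):J\subset\mathcal O_X\text{ a coherent ideal with }f\in J_\eta\},\qquad|f|=\exp(-\varphi(f)).$$
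Taking $J=\mathcal O_X$ gives $\varphi\ge0$, and (S2) gives $\varphi(1)=0$. The ideals $J+J'$ and $JJ'$ are quotients of $J\oplus J'$ and $J\otimes J'$. Hence $|\cdot|$ is ultrametric and submultiplicative. It does not depend on $q$.

We claim that $\rho(c)>0$ for every nonzero $c$ in the maximal ideal of $R$. Completing $c$ to a system of parameters, we find a subvariety of dimension $d+1$ that contains $W$ and on which $c$ is not identically zero. Let $Y$ be its normalization, and let $E\subset Y$ be a prime divisor lying over $W$. The normalization $V_1$ of $E$ is a cover of $V$. As $Y$ is quasi-projective, there is a Cartier divisor $D\le E$ with coefficient one along $E$.

Suppose $c^m\in J_\eta$, and let $j=\operatorname{ord}_E(J\mathcal O_Y)\le m\operatorname{ord}_Ec$. Then $J\mathcal O_Y\subset\mathcal O_Y(-jD)$, with equality at the generic point of $E$. Pulling back to $V_1$ gives $\lambda(J)\le-j\deg(D|_{V_1})$. So $\varphi(c^m)=O(m)$, which proves the claim.

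*Step 3. The Cartier operator is bounded for this seminorm.*

Fix $\omega$ with $K_X=\operatorname{div}\omega$. Write $N=K_X+\Delta=\sum r_iN_i$, with $N_i$ effective Cartier and $r_i\in\mathbb R$. Put
$$G=\sum N_i,\qquad B_q=\sum\lfloor(1-q)r_i\rfloor N_i.$$
Since $\Delta\ge0$, we have $B_q\le(1-q)K_X$. The map $\Phi_\omega$ sends $\mathcal O_X((1-q)K_X)$ into $\mathcal O_X$, as one checks on the smooth locus. So it defines a map $F^e_*\mathcal O_X(B_q)\to\mathcal O_X$.

Let $b$ generate $\mathcal O_X(B_q)$ at $\eta$, and define $\Psi:R\to R$ by $\Psi(f)=\Phi_\omega(bf)$. If $f\in J_\eta$, then $\Psi(f)$ lies in the stalk of the image of $F^e_*(J\otimes\mathcal O_X(B_q))\to\mathcal O_X$. By (5.1),
$$\varphi(\Psi f)\ge\frac{\varphi(f)}q+\varepsilon_q,\qquad\text{where }\ \varepsilon_q=\frac{\deg B_q-c_0}{q}+\delta.$$
Note that $\varepsilon_q\to\delta-\deg N$ as $q\to\infty$.

*Step 4. We apply log canonicity.*

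Choose a nonzero $c$ in the maximal ideal of $R$, independent of $q$, with these properties: $R[1/c]$ is regular, $\omega$ generates its canonical module, and a local equation of $G$ divides $c$.

Then $b$ is a unit in $R[1/c]$. By duality, $\Psi$ generates $\operatorname{Hom}(F^e_*R[1/c],R[1/c])$ over $F^e_*R[1/c]$. Since $F^e_*R[1/c]$ is locally free, $\Psi$ is surjective on $R[1/c]$. For the same reason, a $\Psi$-stable prime $\mathfrak p$ of $R[1/c]$ satisfies $\mathfrak p\subset\mathfrak p^{[q]}$, so it is zero.

Lemma 3.1 therefore gives a valuation $v=v_q$, nonnegative on $R$, with
$$v(G)\le v(c)=-\log\rho(c),\qquad v(\Phi_\omega(bf))\ge v(f)/q+\varepsilon_q\quad(f\in k(X)).$$
By the definitions of $A$ and $B_q$,
$$(q-1)A(v,\omega)\le v(b)-q\varepsilon_q=-v(B_q)-q\varepsilon_q\le(q-1)v(N)+v(G)-q\varepsilon_q.$$
The centre of $v$ is a generization of $\eta$, so Corollary 2.3 gives $A(v,\omega)\ge v(N)$. Hence
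$$q\varepsilon_q\le-\log\rho(c).$$
The right side is independent of $q$. Letting $q\to\infty$ gives $\delta-\deg N\le0$. ∎

## 6. The cone theorem

We use two results from the literature.

**Bend-and-break** [JLR, Theorem 1.1]. *Let $Y$ be a projective variety, $M$ a nef $\mathbb R$-Cartier divisor, and $C$ an irreducible projective curve in the smooth locus with $K_Y\cdot C<0$. Then through each point of $C$ passes a rational curve $\Gamma$ with*
$$M\cdot\Gamma\le(\dim Y+1)\frac{M\cdot C}{-K_Y\cdot C}.$$

The original theorem of Miyaoka and Mori ([MM], [Kol, II.5.8]) has the constant $2\dim Y$. Using it instead gives Theorem A with $2n$ in place of $n+1$.

**The null locus** [Bir, Theorems 1.3 and 1.5]. *Let $L$ be a nef $\mathbb R$-Cartier divisor on a projective scheme. Let $\mathbb E(L)$ be the union of the positive-dimensional subvarieties on which $L$ is not big. Then $\mathbb E(L)=\operatorname{Bs}|D|$ for some Cartier divisor $D$ such that $mL-D$ is ample for some $m>0$. Moreover, $L$ is big on a $d$-dimensional subvariety $W$ exactly when $L^d\cdot W>0$.*

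In Birkar's notation, $D=\langle mL\rangle-A$. The idea of looking for rational curves on the null locus goes back to Keel [Kee].

**Theorem 6.1.** *In the setting of Theorem A, let $L$ be a $\pi$-nef $\mathbb R$-Cartier divisor that is not $\pi$-ample and is positive on $\mathcal C_Z\setminus\{0\}$. Suppose $P=L-(K_X+\Delta)$ is $\pi$-ample. Then some rational curve $\Gamma$ contracted by $\pi$ has $L\cdot\Gamma=0$ and $P\cdot\Gamma\le n+1$.*

*Proof.* By openness of ampleness, $L$ is not ample on some closed fibre $X_s$. Choose $D$ and $m$ as above for $L|_{X_s}$. The set $\operatorname{Bs}|D|$ is nonempty, since otherwise $L|_{X_s}$ would be ample. Let $W$ be one of its irreducible components. Then $d=\dim W\ge1$.

The divisor $L|_W$ is not big. Otherwise it would be the sum of an ample and an effective divisor. All subvarieties of $W$ on which $L$ is not big would then lie in one proper closed subset, and $W$ could not be a component of $\mathbb E(L|_{X_s})$. So $L^d\cdot W=0$. By Kleiman's criterion $W\not\subset Z$, so the pair is lc at the generic point of $W$.

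Let $\nu:V\to W$ be the normalization, and suppress pullbacks from the notation. Let $r<d$ be the largest integer with $L^r\cdot P^{d-r}>0$ on $V$. As $t\downarrow0$,
$$L\cdot(L+tP)^{d-1}=O(t^{d-r}),\qquad P\cdot(L+tP)^{d-1}\ge t^{d-1-r}\,L^r\cdot P^{d-r}.$$
Approximate the ample class $L+tP$ by a rational one and scale. For every $\theta>0$, this gives an ample Cartier divisor $H$ on $V$ for which
$$\deg L<\theta\deg P.$$

Fix $\epsilon>0$ such that $mL-D-\epsilon P$ is ample on $X_s$, and take $\theta<\min\{1,\epsilon/m\}$. Then $\deg D<0$. Let $\mathfrak b\subset\mathcal O_{X_s}$ be the base ideal of $|D|$, and let $\mathfrak a$ be its preimage in $\mathcal O_X$. There is an exact sequence
$$\pi^*\mathfrak m_s\to\mathfrak a\to\mathfrak b\to0.$$
The first term pulls back to a trivial bundle on $V$. The last is a quotient of a direct sum of copies of $\mathcal O(-D)$. Hence $\lambda(\nu^*\mathfrak a)\ge0$, and Theorem 5.1 gives
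$$\delta_H(V)\le\deg(L-P)<-(1-\theta)\deg P.$$

So some purely inseparable cover $V'$ has $-\deg K_{V'}>(1-\theta)\deg P$. A general complete intersection curve for a large multiple of $H$ lies in the smooth locus of $V'$. Apply bend-and-break to it with $M=P+\theta^{-1/2}L$. The image in $W$ of the resulting curve is a rational curve $\Gamma_\theta$ with
$$(P+\theta^{-1/2}L)\cdot\Gamma_\theta\le(d+1)\frac{1+\theta^{1/2}}{1-\theta}.$$

Curves of bounded $P$-degree have only finitely many numerical classes. So one class occurs for a sequence $\theta\to0$. A curve $\Gamma=\Gamma_\theta$ in that class has $L\cdot\Gamma=0$ and $P\cdot\Gamma\le d+1$. ∎

*Proof of Theorem A.* Consider the contracted rational curves $\Gamma$ with $0<-(K_X+\Delta)\cdot\Gamma\le n+1$. Choose one curve $\Gamma_i$ in each of their numerical classes. If $(K_X+\Delta+B)\cdot\Gamma_i<0$, then $B\cdot\Gamma_i<n+1$. This proves the finiteness assertion.

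Let $\mathcal D$ be the right side of the claimed decomposition. Fix a $\pi$-ample $B$ and consider the compact slice $\{B=1\}$ of $\overline{NE}(X/S)$. By the finiteness just proved, the rays of the $\Gamma_i$ accumulate only where $K_X+\Delta\ge0$. So the slice of $\mathcal D$ is the convex hull of a compact set, and $\mathcal D$ is closed.

Suppose $\mathcal D\ne\overline{NE}(X/S)$. Then some $\mathbb R$-Cartier divisor $M$ is nonnegative on $\mathcal D$ but is not $\pi$-nef. Let $t>0$ be minimal such that $L_0=M+tB$ is $\pi$-nef. Then $L_0$ is not $\pi$-ample, and it is positive on $\mathcal D\setminus\{0\}$. In particular, $K_X+\Delta$ is negative at every point of the slice where $L_0$ vanishes.

By compactness and Kleiman's criterion, $mL_0-(K_X+\Delta)$ is $\pi$-ample for $m\gg0$. Theorem 6.1, applied to $mL_0$, gives a rational curve with $L_0\cdot\Gamma=0$ and $0<-(K_X+\Delta)\cdot\Gamma\le n+1$. Its class lies in $\mathcal D\setminus\{0\}$, a contradiction. ∎

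*Proof of Corollary B.* Part (1) is immediate. In (2), the threshold is the infimum of the numbers $H\cdot\Gamma_i/(-(K_X+\Delta)\cdot\Gamma_i)$. These are positive rationals with denominator at most $m(n+1)$, so the infimum is attained.

In (3), finiteness follows by taking $B=-\frac12(K_X+\Delta)$. Since $X$ is normal, $\operatorname{Pic}^0(X)_{\rm red}$ is an abelian variety. The Poincaré bundle defines a morphism from $X$ to its dual. This morphism contracts the $\Gamma_i$, hence every curve, so it is constant. Thus $\operatorname{Pic}^0(X)_{\rm red}=0$, and the group of numerically trivial line bundles is finite. ∎

## 7. Bases of fibrations

*Proof of Theorem C.* Replace $L$ by a multiple and rescale $a$. We may then assume that $a\le1$, that $f_*\mathcal O_X(L)$ is globally generated, and that it generates the algebra $\bigoplus_{m\ge0}f_*\mathcal O_X(mL)$. Put
$$T=\operatorname{Spec}_X\bigoplus_{m\ge0}\mathcal O_X(mL),\qquad Y=\operatorname{Spec}_V\bigoplus_{m\ge0}f_*\mathcal O_X(mL).$$
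Let $r:T\to X$ be the projection and $E\sim-r^*L$ the zero section. The variety $Y$ is normal. The natural morphism $\sigma:T\to Y$ is proper and birational, and it maps $E$ onto the vertex section $V\subset Y$.

Put $\Delta_T=r^*\Delta+(1-a)E$ and $\Delta_Y=\sigma_*\Delta_T\ge0$. Since $K_T+E\sim r^*K_X$, we have $K_T+\Delta_T\sim_{\mathbb R}r^*f^*N$. So $K_Y+\Delta_Y$ is $\mathbb R$-linearly equivalent to the pullback of $N$, and $\sigma^*(K_Y+\Delta_Y)=K_T+\Delta_T$.

We check that $(Y,\Delta_Y)$ is lc at the generic point of $V$. Let $w$ be a divisorial valuation whose centre on $T$ dominates $V$. Let $y$ be a linear fibre coordinate near that centre, and write $K_X=\operatorname{div}\omega$ and $K_T=\operatorname{div}(\omega\wedge d\log y)$. By (V3) and Corollary 2.3,
$$A(w,\omega\wedge d\log y)\ge A(w|_{k(X)},\omega)\ge w(r^*(K_X+\Delta))\ge w(K_T+\Delta_T),$$
as required.

The ideal $\mathfrak a$ of the vertex section is a quotient of the pullback of $f_*\mathcal O_X(L)$, so $\lambda(\mathfrak a|_V)\ge0$. Theorem 5.1 gives $N\cdot H^{d-1}\ge\delta_H(V)$. Finally, if $\delta_H(V)<0$, then some cover of $V$ is uniruled by [MM], and hence so is $V$. ∎
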